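\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sX}{\mathsf X}
\newcommand{\sM}{\mathsf M}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\sg}{\mathsf g}
\newcommand{\sq}{\mathsf q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
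\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Universality between the Ginibre ensembles]{Bulk universality across the symplectic-to-complex and real-to-complex Ginibre transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $n\times n$ non-Hermitian matrices with independent entries that interpolate between quaternion or real entries ($\sigma=1$) and complex entries ($\sigma=0$). The parameter $\sigma$, the laws of the entries and the base point may all depend on $n$. We determine every local limit of the eigenvalues in the bulk. When $1-\sigma$ is of order $1/n$, the limits near the real axis form a one-parameter family of point processes joining the Pfaffian symplectic or real Ginibre process to the determinantal complex one. We compute all of their correlation functions. Universality follows from a two-moment theorem that is uniform in $\sigma$. Its proof uses Ward identities and needs no Gaussian component in the entries.
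\end{abstract}
\maketitle

\section{Introduction and main results}

Let $d\in\{1,2\}$, $n=dN$ and $\epsilon=(-1)^{d-1}$. Put $J=1$ if $d=1$ and $J=\begin{psmallmatrix}0&1\\-1&0\end{psmallmatrix}$ if $d=2$. The same letter denotes direct sums of copies of $J$, so that $J^T=\epsilon J$. We write $\widetilde B=J\bar BJ^T$. The algebra $\K=\{B\in M_d(\C):\widetilde B=B\}$ consists of the real numbers if $d=1$ and of the quaternions if $d=2$. Our model is
\[
X=n^{-1/2}(\xi_{ij})_{i,j=1}^N\in M_n(\C),
\]
where the blocks $\xi_{ij}\in M_d(\C)$ are independent and centred, and each block $\xi=(\xi^{ab})$ satisfies
\begin{equation}\label{model}
\E\,\xi^{ab}\overline{\xi^{ce}}=\delta_{ac}\delta_{be},\qquad \E\,\xi^{ab}\xi^{ce}=\sigma J_{ac}J_{be},\qquad \E\|\xi\|^q\le\mu_q\quad(q\ge1).
\end{equation}
The constants $\mu_q$ are fixed, while $\sigma\in[0,1]$ and the laws of the blocks may depend on $n$. An example is $\xi=\sqrt{(1+\sigma)/2}\,\alpha+i\sqrt{(1-\sigma)/2}\,\beta$, with $\alpha,\beta$ independent normalised isotropic elements of $\K$, possibly discrete. For $d=1$, every matrix with i.i.d.\ centred complex entries of variance $1/n$ and bounded rescaled moments is of this form after multiplication by a phase.

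For Gaussian entries, $\sigma=0$ gives the complex Ginibre ensemble and $\sigma=1$ gives the real or symplectic one \cite{Gin}. The first is determinantal. The other two have Pfaffian limits near the real axis \cite{Kan,BS,ABK}. Byun and Charlier \cite{BC} showed, for the symplectic induced Ginibre ensemble in the almost-circular regime, how a Pfaffian limit turns into a determinantal one as the base point leaves the axis. Their model is exactly solvable and has an exact quaternion symmetry. We ask what happens, in the bulk of the circular law, when both features are given up.

For Hermitian matrices, weak breaking of the real or quaternion symmetry leads to the ensembles of Pandey and Mehta \cite{PM,MP}; see \cite{UMP} for their universality. In the non-Hermitian setting, the closest work is that of Fyodorov \cite{Fyo}, who found the weakly non-real regime at the level of the mean density, for Gaussian entries and $d=1$. Crumpton and Mezzadri \cite{CM} computed the density for a Gaussian interpolation between complex and complex symmetric matrices.

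For non-Gaussian entries, Tao and Vu \cite{TV} proved local universality under four matching moments. The matching condition was removed at the edge in \cite{CESedge}. In the bulk it was removed by Maltsev and Osman \cite{MO} for complex entries, and by Osman \cite{Osm} and Dubova and Yang \cite{DY} for real entries. These bulk results concern a fixed entry law in a fixed symmetry class. For block entries, including quaternions, the circular law is proved in \cite{NO}.

This paper has two main results.
\begin{enumerate}[label=(\roman*)]
\item \textbf{(Scaling limits)} Theorem~\ref{thm:main} lists all bulk limits of the model \eqref{model}, with explicit correlation functions for the intermediate processes.
\item \textbf{(Two-moment universality)} Theorem~\ref{thm:two} compares $X$ with the Gaussian matrix of the same covariance, with a polynomial error that is uniform in $\sigma$ and in the base point.
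\end{enumerate}
We do not treat the spectral edge, and we have not tried to weaken the moment assumption.

\subsection{Scaling limits}
Fix $r<1$ and let $p=p_n$ satisfy $|p|\le r$. With $\lambda_1,\dots,\lambda_n$ the eigenvalues of $X$, set
\[
\Xi_n=\sum_{j=1}^n\delta_{\sqrt n(\lambda_j-p)},\qquad s_n=n(1-\sigma)(1-|p|^2),\qquad t_n=\sqrt n\,\im p .
\]
Correlation functions are taken with respect to $dA(w)=d^2w/\pi$. Let $\Xi^{\C}$ be the determinantal process with kernel $e^{w\bar w'-|w|^2/2-|w'|^2/2}$. Let $\Xi^0$ be the limit in law of $\Xi_n$ for Gaussian entries, $\sigma=1$, $p=0$ and even $n$. It is symmetric under conjugation and is described by Pfaffians of a locally bounded kernel \cite{Kan,BS}. By Hadamard's inequality, the number of its points in a disc therefore has exponential moments. For $d=2$ its pre-kernel is, up to scaling, the limit $\rho\to\infty$ of the pre-kernel in \cite{BC}.

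To describe the intermediate processes, fix $w\in\C^k$ and put $W=\diag(w_1,\dots,w_k,\bar w_1,\dots,\bar w_k)$. We write $\|\cdot\|$ for the Hilbert--Schmidt norm and integrate over three matrices.
\begin{itemize}
\item $T$ is $k\times k$ upper triangular with diagonal $w$, and $dT=\prod_{i<j}dA(T_{ij})$.
\item $S=\epsilon S^T$ is a complex $k\times k$ matrix with $S^*S<1$. Lebesgue measure $dS$ is normalised so that $e^{-\|S\|^2/2}$ has integral one over the space $\{S=\epsilon S^T\}$.
\item $\cU$ lies in $\cM=\{\cU\in U(2k):\cU^T=-\epsilon\cU\}$, and $d\cU$ is the probability measure invariant under $\cU\mapsto O\cU O^T$, $O\in U(2k)$.
\end{itemize}
With $\mathbb T=T\oplus\bar T$ and $\mathbb S=\begin{psmallmatrix}0&S^*\\S&0\end{psmallmatrix}$, define
\[
\sq_\sigma(T)=\tfrac12\Tr\big[\mathbb T^*(1+\mathbb S)\mathbb T(1+\sigma\mathbb S)^{-1}\big],\qquad
\kappa=\Tr\frac{S^*S}{1-S^*S},\qquad
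\Omega(S)=\begin{pmatrix}S^*&\epsilon\\1&\epsilon S\end{pmatrix}.
\]
If $Q$ and $\sL$ each consist of four $k\times k$ blocks, then $Q_{\rm d}=Q_{11}\oplus Q_{22}$ and $Q\circ \sL=[Q_{ab}\otimes \sL_{ab}]_{a,b=1,2}$. For antisymmetric $A,B$, let $\cD(m;A,B)$ be the Pfaffian of $\begin{psmallmatrix}A&m\\-m^T&-B\end{psmallmatrix}$, with the sign fixed by $\cD(m;0,0)=\det m$. Thus $\cD^2=\det\begin{psmallmatrix}m&A\\B&m^T\end{psmallmatrix}$, and $\cD(m;cA,B)=\cD(m;A,cB)$. For $s>0$ and $m=\bigoplus_{j=1}^k(\bar T-w_j)$, set
\begin{equation}\label{Rk}
\begin{split}
R_k^s(w)={}&\frac{\prod_{i<j}|w_i-w_j|^2}{\prod_{j=0}^{k-1}(2j+d-1)!}\int
\frac{\exp\big(-\sq_1(T)-s\kappa+\frac12\Tr W\cU W\cU^*-\frac s2\|\cU_{\rm d}\|^2\big)}{\det(1-S^*S)^{k+\epsilon/2}}\\
&\times\cD\big(m\oplus\bar m;\ \cU\circ\epsilon\Omega(S)^{-1},\ 2s\,\bar\cU\circ\Omega(-S)\big)\,dS\,dT\,d\cU .
\end{split}
\end{equation}

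\begin{thm}\label{thm:main}
For each $s>0$ there is a point process $\Xi^s$, unique in law, with correlation functions $R_k^s$. For every $X$ satisfying \eqref{model}, the following limits hold in law for the vague topology.
\begin{itemize}
\item[(a)] \textbf{\textup{Determinantal regime.}} If $s_n+|t_n|\to\infty$, then $\Xi_n\to\Xi^\C$.
\item[(b)] \textbf{\textup{Transition regime.}} If $s_n\to s\in[0,\infty)$ and $t_n\to t\in\R$, then $\Xi_n$ converges to the translate $\Xi^s-it$.
\item[(c)] \textbf{\textup{From Pfaffian to determinantal.}} The law of $\Xi^s$ is a continuous injective function of $s\in[0,\infty)$, and $\Xi^s-it\to\Xi^\C$ as $s+|t|\to\infty$.
\end{itemize}
\end{thm}

Every sequence has a subsequence covered by (a) or (b), so there are no other bulk limits.

\begin{remark}
For $k=1$ and $v=\im w$, formula \eqref{Rk} reduces to
\begin{equation}\label{R1}
R_1^s(w)=\int_I(4v^2+2su^2)\,e^{-(2v^2+s)|1-u^2|}\,du,\qquad I=\begin{cases}[1,\infty),&d=1,\\ [0,1],&d=2.\end{cases}
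\end{equation}
For $d=1$ one substitutes $u^2=(1-|S|^2)^{-1}$; this is the weakly non-real regime of \cite{Fyo}. For $d=2$ one has $S=0$, and $u=|\cU_{12}|$ is uniform on $[0,1]$. Integration by parts gives
\begin{equation}\label{R10}
R_1^s(0)=1+\epsilon\int_Ie^{-s|1-u^2|}\,du .
\end{equation}
So the axis attracts eigenvalues for $d=1$ and repels them for $d=2$, and both effects weaken strictly as $s$ grows. Setting $s=0$ in \eqref{R1} gives the known densities of non-real eigenvalues. For $d=1$, an additional mass of $1/\sqrt{2\pi}$ points per unit length collapses onto the axis as $s\to0$, which is the density of real eigenvalues in \cite{EKS}.
\end{remark}

\subsection{Two-moment universality}
Let $X^G$ be the Gaussian matrix satisfying \eqref{model} with the same $\sigma$ as $X$, and let $\Xi_n^G$ be its rescaled eigenvalue process. We write $\Xi(f)=\int f\,d\Xi$.

\begin{thm}\label{thm:two}
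There is an absolute constant $c>0$ with the following property. If $f\in C_c^\infty(\C)$ is real and $\phi\in C^\infty(\R)$ is bounded together with each of its derivatives, then
\[
\big|\E\,\phi(\Xi_n(f))-\E\,\phi(\Xi_n^G(f))\big|\le Cn^{-c}
\]
for all $\sigma\in[0,1]$ and $|p|\le r$. The constant $C$ depends only on $r,f,\phi$ and $(\mu_q)$.
\end{thm}

\subsection{Outline}
Theorem~\ref{thm:two} reduces Theorem~\ref{thm:main} to Gaussian entries. In Section~\ref{sec:formula} we express the Gaussian correlation functions as integrals of fixed dimension. The tools are the partial Schur decomposition \cite{EKS,MO} and the standard Grassmann duality for characteristic polynomials, as used in \cite{MO,Osm}. Section~\ref{sec:gauss} contains the asymptotic analysis and shows that the limiting correlation functions determine the process.

Theorem~\ref{thm:two} is proved in Section~\ref{sec:two}. As in \cite{TV}, we replace the entries one at a time. Since only two moments match, the third and fourth order terms have to be small by themselves. We deduce this from two Ward identities. One comes from conjugation by a rotation of two coordinates, and the other from rescaling one column of $X-p$. Ward identities also underlie the approach of Bourgade and Huang \cite{BH} to Hermitian universality, where they characterise the limit. Here they only estimate the replacement error, so the comparison needs no knowledge of the limit. Appendix~\ref{app} contains the local law that we use.

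\subsection{Notation}
We write $p=x+iy$, $g=\sqrt{1-|p|^2}$ and $\gamma=n\Gamma$, where
\begin{equation}\label{Gamma}
\begin{split}
\Gamma&=|1-\sigma p^2|^2-\sigma^2g^4=|p-\sigma\bar p|^2+(1-\sigma^2)g^2\\
&=(1-\sigma)(1+\sigma-2\sigma|p|^2)+4\sigma y^2\asymp 1-\sigma+y^2 .
\end{split}
\end{equation}
For $Y=X-z$ let
\[
L(z,\eta)=\log\det(Y^*Y+\eta^2),\qquad \cK(z,\eta)=\eta^2\Tr(Y^*Y+\eta^2)^{-1}=\tfrac12\eta\,\partial_\eta L .
\]
Girko's formula reads
\begin{equation}\label{Girko}
\Xi_n(f)=\frac1{4\pi}\int\Delta f(w)\,L(p+w/\sqrt n,0)\,d^2w .
\end{equation}
The relation $a\prec b$, or $a=O_\prec(b)$, means that $\PP(\|a\|>n^\delta b)\le n^{-D}$ for all $\delta,D>0$ and large $n$. All variables to which it is applied have polynomially bounded moments, so such bounds pass to expectations. Constants $c,C>0$ may change from line to line.

\section{Partial Schur decomposition and an integral formula}\label{sec:formula}

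In this section and the next, $X$ is Gaussian, $\sX=\sqrt nX$, and $R_{n,k}$ denotes the $k$-point function of $\Xi_n$. The variable $Q$ runs over the $2k\times2k$ matrices with $Q^T=-\epsilon Q$. This space has complex dimension $b=k(2k-\epsilon)$, and we normalise $\int e^{-\|Q\|^2/2}dQ=1$.

\begin{lem}\label{lem:dual}
Let $Y_1,\dots,Y_{2k}$ be jointly Gaussian square matrices with means $m_\alpha$ and
\[
\E(Y_\alpha-m_\alpha)_{ab}(Y_\beta-m_\beta)_{ce}=(\sL_{\alpha\beta})_{ac}(\sR_{\alpha\beta})_{be},
\]
where $\sL_{\alpha\beta}^T=\epsilon\sL_{\beta\alpha}$ and $\sR_{\alpha\beta}^T=\epsilon\sR_{\beta\alpha}$. Then
\[
\E\prod_\alpha\det Y_\alpha=\int\cD\Big(\bigoplus_\alpha m_\alpha;\ [Q_{\alpha\beta}\sL_{\alpha\beta}],\ [\bar Q_{\alpha\beta}\sR_{\alpha\beta}]\Big)e^{-\|Q\|^2/2}\,dQ .
\]
\end{lem}

\begin{proof}
Write the product as the Grassmann integral of $\exp\sum_\alpha\bar\chi_\alpha Y_\alpha\chi_\alpha$. Averaging replaces $Y_\alpha$ by $m_\alpha$ and produces $\exp(-\frac12\sum l_{\alpha\beta}r_{\alpha\beta})$, where $l_{\alpha\beta}=\bar\chi_\alpha\sL_{\alpha\beta}\bar\chi_\beta$ and $r_{\alpha\beta}=\chi_\alpha\sR_{\alpha\beta}\chi_\beta$. Both arrays have the symmetry of $Q$. This factor is therefore the Gaussian average of $\exp\frac12\sum(Q_{\alpha\beta}l_{\alpha\beta}-\bar Q_{\alpha\beta}r_{\alpha\beta})$. The remaining Grassmann integral is the Pfaffian $\cD$.
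\end{proof}

For $0\le u<1$ define
\[
\psi(u)=x\frac{\sigma(1-\sigma)u}{1-\sigma u}-iy\frac{\sigma(1+\sigma)u}{1+\sigma u},\qquad h_0(u)=\frac12\log\frac{1-\sigma^2u}{1-u},\qquad h=h_0-\re(\bar p\psi).
\]
Let $Z_0=p1_k\oplus\bar p1_k$, $Z=Z_0+W/\sqrt n$ and $Q_\sigma=Q-(1-\sigma)Q_{\rm d}$. Set
\begin{gather*}
\mathcal E=\sq_\sigma\big(T-\sqrt n\,\psi(S^*S)\big)+n\Tr h(S^*S),\\
\sM=\begin{pmatrix}Z&Q\\-Q_\sigma^*&Z\end{pmatrix},\qquad
\mathcal F=(\det\sM)^{(n-2k)/2}\,e^{-\frac n2(\|Z\|^2+\|Q\|^2-2k)} .
\end{gather*}
The power of $\det\sM$ stands for the polynomial that equals $(\det Z)^{n-2k}$ at $Q=0$.

\begin{prop}\label{prop:exact}
Let $\sigma<1$ and $n\ge2k+2$. Then
\begin{equation}\label{exact}
R_{n,k}(w)=C_{n,k}\,e^{\|W\|^2/2}\prod_{i<j}|w_i-w_j|^2\int\frac{e^{-\mathcal E}\,\mathcal F\,\mathcal P}{\det(1-S^*S)^{k+\epsilon/2}}\,dS\,dT\,dQ .
\end{equation}
Here $C_{n,k}\sim(2\pi)^{-k/2}n^{b/2}$ depends only on $n,k,d$, and $\mathcal P=\cD(m_n\oplus\bar m_n;\,Q\circ\epsilon\Omega(S)^{-1},\,n\bar Q\circ\sR)$, where
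\begin{equation}\label{mR}
\begin{split}
m_n&=\bigoplus_{j=1}^k\big[\sqrt n(\sigma\bar p-p)+\sigma\bar T-w_j\big]+O\big((1-\sigma)(\sqrt n+\|T\|)\kappa\big),\\
\sR&=(1-\sigma^2)\big[\Omega(-\sigma S)+O((1-\sigma)\kappa)\big].
\end{split}
\end{equation}
\end{prop}

\begin{proof}
Put $\zeta_j=\sqrt np+w_j$ and $T_n=\sqrt np+T$. The partial Schur decomposition \cite[Section 4]{MO}, valid for any random matrix with a density, gives
\begin{equation}\label{Schur}
R_{n,k}(w)=\frac{\prod_{i<j}|w_i-w_j|^2}{\prod_{j=1}^k(n-j)!}\,\E_V\!\int\varrho_V(VT_n)\,\E\Big[\prod_j|\det(\sX'-\zeta_j)|^2\,\Big|\,\sX V=VT_n\Big]dT .
\end{equation}
Here $V$ is a uniform $n\times k$ isometry, $\varrho_V$ is the density of $\sX V$ with respect to $dA^{\otimes nk}$, and $\sX'$ is the map induced on $\C^n/\operatorname{ran}V$. Let $\check V=J\bar V$ and $S=\check V^*V$.

\emph{The law of $S$.} Take $V=\mathsf Ga^{-1/2}$, where $\mathsf G$ is standard complex Gaussian and $a=\mathsf G^*\mathsf G$. The Gram matrix of $(\mathsf G,J\bar{\mathsf G})$ is the complex form of a real ($d=1$) or quaternion ($d=2$) Wishart matrix. Its density is proportional to $e^{-\Tr a}$ times the power $(n-2k-\epsilon)/2$ of its determinant $(\det a)^2\det(1-S^*S)$. Its off-diagonal block is $\bar a^{1/2}Sa^{1/2}$. Hence $S$ has density $c_n\det(1-S^*S)^{(n-2k-\epsilon)/2}$, and $c_n\sim n^{k(k+\epsilon)/2}$.

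\emph{The density of $\sX V$.} The matrix $\mathsf O=(\sX V,\widetilde\sX\check V)=(\sX V,J\overline{\sX V})$ has rows that are uncorrelated in the Hermitian sense, each with covariance $1+\sigma\mathbb S$. On the conditioning event, $\mathsf O=(V,\check V)(T_n\oplus\bar T_n)$. Therefore
\[
\varrho_V(VT_n)=\det(1-\sigma^2S^*S)^{-n/2}e^{-\sq_\sigma(T_n)} .
\]
For a function $a(u)$, the real bilinear form associated with $\sq_\sigma$ pairs $a(S^*S)$ with an arbitrary $k\times k$ matrix $T'$ to give $\re\Tr[a_1(S^*S)T']$, where $a_1=(\bar a-\sigma ua)/(1-\sigma^2u)$. For $a=p+\psi$ one finds $a_1=\bar p$. Expanding around $\sqrt n\,a(S^*S)$, we get
\[
\sq_\sigma(T_n)=\sq_\sigma\big(T-\sqrt n\psi(S^*S)\big)-n\re\big(\bar p\Tr\psi(S^*S)\big)+\tfrac n2\|Z\|^2-\tfrac12\|W\|^2 .
\]

\emph{The determinants.} Let $V'=(\check V-VS^*)(1-SS^*)^{-1}$, so that $V'^*V=0$ and $V'^*\check V=1$. Choose an orthonormal frame $O$ of $\operatorname{ran}(V,\check V)^\perp$ with $J\bar O=OJ$. Then $\sX'$ is represented by $(V',O)^*\sX(\check V,O)$, and its complex conjugate is similar to $(J\bar V',O)^*\widetilde\sX(\epsilon V,O)$. By \eqref{model},
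\[
\E\,\sX_{ab}\widetilde\sX_{ce}=J_{ac}J_{be},\qquad \E\,\sX_{ab}\sX_{ce}=\E\,\widetilde\sX_{ab}\widetilde\sX_{ce}=\sigma J_{ac}J_{be}.
\]
Conditioning on $\mathsf O$ changes only the second factor in these products. So Lemma~\ref{lem:dual} applies, and all its data split into a block of size $k$ and a block of size $n-2k$.

On the large block, $\sL_{\alpha\beta}=J$ and $\sR_{\alpha\beta}$ is $\sigma J$ or $J$. Since $J^2\bar Q=-Q^*$, this block contributes $n^{k(n-2k)}(\det\sM)^{(n-2k)/2}$ after the substitution $Q\to\sqrt nQ$.

On the small block, the left factor is $(V',J\bar V')^*(J\bar V',\epsilon V')=\epsilon\Omega(S)^{-1}$. The conditional mean of $V'^*\sX\check V$ is
\[
V'^*\mathsf O(1+\sigma\mathbb S)^{-1}\begin{pmatrix}S^*\\ \sigma\end{pmatrix}=\sigma\bar T_n(1-\sigma^2SS^*)^{-1}(1-SS^*),
\]
which gives $m_n$. To find the right factor, subtract the $\mathsf O$-measurable matrix $\sigma\widetilde\sX\check V$ from $\sX\check V$, and do likewise for the conjugate. Before conditioning, the differences have right factor $(1-\sigma^2)\Omega(-\sigma S)$. Their covariance with $\mathsf O$ is $O((1-\sigma^2)\|S\|)$. Conditioning thus changes the right factor by $O((1-\sigma^2)^2\kappa)$, which proves \eqref{mR}.

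Collecting the factors gives \eqref{exact} with $C_{n,k}=c_nn^{k(n-2k)+b}e^{-nk}/\prod_{j=1}^k(n-j)!$. Stirling's formula gives its asymptotics.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:gauss}

By Theorem~\ref{thm:two}, it suffices to treat Gaussian entries. In Subsections~\ref{ss:dom}--\ref{ss:a} we assume that $\sigma<1$ and that $n(1-\sigma)$ is bounded below by a positive constant. All estimates there are uniform for bounded $w$.

\subsection{A bound on the integrand}\label{ss:dom}
Let
\[
\varphi=\tfrac12\log\det\sM-\tfrac12(\|Z\|^2+\|Q\|^2-2k),
\]
so that $\mathcal F=e^{n\varphi}(\det\sM)^{-k}$. At the points where we expand $\varphi$ below, $\det\sM=1$. The polynomial in $\mathcal F$ equals $+1$ there, by continuity from $|p|=1$, $Q=0$.

\begin{lem}\label{lem:dom}
For large $n$, the modulus of the integrand in \eqref{exact} is at most
\[
C\gamma^{k^2}\exp\Big(-c\big[\|T\|^2+\gamma\|S\|^2+\gamma\|Q_{\rm d}\|^2+n\dist(Q,g\cM)^2\big]\Big).
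\]
\end{lem}

\begin{proof}
By Jensen's inequality and $(1+\sigma^2)/2\ge\sigma$,
\[
h_0(u)=\frac12\int_{\sigma^2}^1\frac{u\,da}{1-au}\ge\frac{(1-\sigma^2)u}{2(1-\sigma u)}\ge\frac{\sigma(1-\sigma)u}{1-\sigma u}.
\]
Thus $h\ge(1-x^2)h_0+\sigma y^2u\ge c(h_0+\Gamma u+|\psi|^2)$. Also $\sq_\sigma(\cdot)\ge\frac12\|\cdot\|^2$, because $1+\sigma\mathbb S\le2$. Hence
\[
\mathcal E\ge c\big(\|T\|^2+\gamma\|S\|^2+n\Tr h_0(S^*S)\big).
\]
We have $e^{2h_0}=1+(1-\sigma^2)u/(1-u)$, and $n(1-\sigma)$ is bounded below. By Bernoulli's inequality, $e^{-cn\Tr h_0(S^*S)}$ therefore absorbs any fixed power of $1+\kappa$.

Next, apply $\log a\le\frac12(a^2-1)-\frac12(a-1)^2$ to the singular values of $\sM$. This gives
\[
\re\varphi\le-\tfrac14\dist(\sM,U(4k))^2-\tfrac14(1-\sigma^2)\|Q_{\rm d}\|^2 .
\]
At $Z=Z_0$, the first block row of $\sM\sM^*-1$ is $(QQ^*-g^2,\ Q\bar Z_0-Z_0Q_\sigma)$. The second entry has norm at least $|y|\|Q_{\rm d}\|$. The unitary polar factor of $Q$ can be chosen in $\cM$. It follows, the case of large $\|Q\|$ being immediate, that
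\begin{equation}\label{rephi}
\re\varphi\le-c\big(\dist(Q,g\cM)^2+\Gamma\|Q_{\rm d}\|^2\big)+C\|Z-Z_0\|^2 .
\end{equation}
Moreover $|\mathcal F|\le Ce^{(n-2k)\re\varphi}$.

Finally, $\cD$ is homogeneous of degree $2k^2$ in $\mathcal P$. By \eqref{Gamma} and \eqref{mR}, $|\mathcal P|\le C\gamma^{k^2}(1+\kappa+\|T\|+\|Q\|)^C$. Since $\det(1-S^*S)^{-1}\le(1+\kappa)^k$, the lemma follows.
\end{proof}

\subsection{Correlation functions in case (b)}\label{ss:b}
Let $s_n\to s>0$. After translating by $it_n$, we may assume $p=x$. We claim that $R_{n,k}\to R_k^s$.

For fixed $S,T$ we have $\mathcal E\to\sq_1(T)+s\kappa$. Near $g\cM$ write $Q=(g+H/\sqrt n)\cU$, where $\cU\in\cM$ and $H=H^*=\cU H^T\cU^*$. Both $H$ and $\cU$ have $b$ real degrees of freedom. By invariance and homogeneity,
\[
dQ=\mathrm{const}\cdot(g/\sqrt n)^b\big(1+O(\|H\|/\sqrt n)\big)\,dH\,d\cU .
\]
Lemma~\ref{lem:dom} justifies dominated convergence in these variables. Since $n(1-\sigma^2)g^2\to2s$, the factor $\mathcal P$ tends to the Pfaffian in \eqref{Rk}.

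Put $W'=\cU W\cU^*$. If $Q_\sigma$ is replaced by $Q$, then $\sM$ is conjugate to
\[
\begin{pmatrix}x&g\\-g&x\end{pmatrix}+\frac1{\sqrt n}\begin{pmatrix}W&H\\-H&W'\end{pmatrix}.
\]
Expand $\log\det$ to second order. Restoring $Q_\sigma$ adds $-\frac n2(1-\sigma)\|Q_{\rm d}\|^2+o(1)$ to $n\varphi$. The result is
\[
n\varphi=-\tfrac12\|W\|^2+\tfrac12\Tr WW'-\tfrac s2\|\cU_{\rm d}\|^2-\Tr\big(gH+\tfrac x2(W+W')\big)^2+o(1).
\]
The matrix $W+W'$ belongs to the complexification of the space of $H$'s. The integral over $H$ is thus a constant times $g^{-b}$, which cancels the factor $g^b$. This proves the claim up to a constant that depends only on $k$ and $d$.

The same expansion shows that this constant is the limit of $C_{n,k}\int\mathcal F\,dQ$ at $Z=0$, $\sigma=1$. By Lemma~\ref{lem:dual}, that quantity equals $c_n\E(\det\mathsf G)^{2k}/\prod_{j=1}^k(n-j)!$, where $\mathsf G$ is a real or symplectic Ginibre matrix of complex size $n-2k$ with entries of variance one. Gram--Schmidt orthogonalisation gives
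\[
\E(\det\mathsf G)^{2k}=\prod_{j=0}^{k-1}\frac{(n-2k+2j+d-1)!}{(2j+d-1)!},
\]
and the constant in \eqref{Rk} follows.

\subsection{Correlation functions in case (a)}\label{ss:a}
Now let $\gamma\to\infty$, which is the hypothesis of (a). We show that $R_{n,k}(w)=I(p,w)+o(1)$, with $I$ independent of $\sigma$. Since $\sigma=0$ is allowed, $R_{n,k}$ then has the same limit as in the complex Ginibre ensemble.

Write $Q=\begin{psmallmatrix}Q_1&B\\-\epsilon B^T&Q_2\end{psmallmatrix}$. By Lemma~\ref{lem:dom}, we may restrict to a small neighbourhood of $\{Q_{\rm d}=0,\ B\in gU(k)\}$ at a cost $O(\gamma^{k^2}e^{-c\gamma})$. There we use the coordinates
\[
B=(g^2+P-Q_1Q_1^*)^{1/2}U,\qquad Q_2=D-U^T\bar Q_1U,\qquad P=P^*,\quad U\in U(k).
\]
Lebesgue measure on square complex matrices is a constant times $d(BB^*)\,dU$, so the Jacobian is constant. The manifold $g\cM$ is given by $P=D=0$.

Rescale $S,Q_1$ by $\gamma^{-1/2}$ and $P,D$ by $n^{-1/2}$. This produces the factor $\gamma^{-k^2}n^{-b/2}$, and Lemma~\ref{lem:dom} provides a fixed Gaussian majorant. It is therefore enough to consider bounded values of the rescaled variables. For these, $h'(0)=\Gamma/2$ gives
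\[
\mathcal E=\|T\|^2+\tfrac\gamma2\|S\|^2+o(1).
\]
Since $S$ and $Q_{\rm d}$ tend to zero, \eqref{mR} and \eqref{Gamma} give
\[
\gamma^{-k^2}\mathcal P=\Big(\frac{|p-\sigma\bar p|^2+(1-\sigma^2)g^2}{\Gamma}\Big)^{k^2}+o(1)=1+o(1).
\]

View $\varphi$ as a smooth function of $Q_1$ and $\nu=(P,D,Z-Z_0)$, with parameters $U,p,\sigma$. When $\sM$ is unitary, $\delta\log\det\sM=\Tr\sM^*\delta\sM$. This shows that $\varphi$ and its first variations in $Q$ and $Z$ vanish in two situations: at $Q_1=\nu=0$, and at $\nu=0$ for every $Q_1$ if $(y,\sigma)=(0,1)$. A change of $y$ is such a variation. Consequently $\varphi(Q_1,0)=O(\Gamma)$ and $\partial_\nu\varphi(Q_1,0)=O(\sqrt\Gamma)$, and the same bounds hold for their $Q_1$-derivatives. If $\varphi^{(2)}$ is the quadratic Taylor polynomial at the origin, then
\[
\varphi-\varphi^{(2)}=O\big((\|Q_1\|+\|\nu\|)(\Gamma\|Q_1\|^2+\|\nu\|^2)\big)=o(1/n).
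\]
By \eqref{rephi}, $e^{n\varphi^{(2)}}$ also has a fixed Gaussian majorant in the rescaled variables.

The function $\varphi$ is even in $Q_{\rm d}$. Hence $\varphi^{(2)}$ is the sum of a form in $(P,Z-Z_0)$, which does not involve $\sigma$, and a form in $(Q_1,Q_2)$. After the unitary change $\bar UQ_2U^*\to Q_2$, the latter is
\[
-\tfrac12\Big[(1-\sigma\bar p^2)\|Q_1\|^2+(1-\sigma p^2)\|Q_2\|^2+g^2\Tr Q_1^TQ_2+\sigma^2g^2\,\overline{\Tr Q_1^TQ_2}\Big].
\]
The bracket is a sesquilinear form in $(Q_1,\bar Q_2)$ whose $2\times2$ matrix has determinant $\Gamma$. The corresponding Gaussian integral is a constant times $(n\gamma)^{-k(k-\epsilon)/2}$. This is exactly the scaling factor of $(Q_1,D)$, so no dependence on $\sigma$ remains.

\subsection{Convergence in law}
We now allow all $\sigma\in[0,1]$. We write $\|\cdot\|_q$ for the $L^q$ norm of a random variable.

\begin{lem}\label{lem:small}
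For Gaussian $X$, all $z\in\C$, $0<\vartheta\le1$ and $q\ge1$, we have $\|\cK(z,\vartheta/n)\|_q\le Cq\,\vartheta^{c/q}$, with absolute constants.
\end{lem}

\begin{proof}
Let $\chi$ be a centred Gaussian $d\times d$ matrix whose entries are orthonormal in complex $L^2$. We first show that, uniformly in deterministic $a$,
\begin{equation}\label{ball}
\PP\big(s_{\min}(\chi+a)\le u\big)\le Cu^c .
\end{equation}
The support of $\chi$ is a real subspace whose complex span is $M_d(\C)$, so $\det\chi$ is not constant. By compactness its variance is bounded below. For $d=2$, the part of $\det(\chi+a)$ that is linear in $\chi$ has variance $\|a\|^2$. Hence $\E|\det(\chi+a)|^2\ge c(1+\|a\|)^{2d-2}$. The Carbery--Wright inequality \cite{CW} states that $\PP(|\pi|\le u\E|\pi|)\le Cu^{1/4}$ for a nonzero polynomial $\pi$ of degree at most four in Gaussian variables. Apply it to $|\det(\chi+a)|^2$. Then \eqref{ball} follows from $s_{\min}\ge|\det|/\|\cdot\|^{d-1}$ and $\PP(\|\chi\|>u^{-1/2})\le Cu$.

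Let $\eta=\vartheta/n$. Split $Y=(Y_1,Y')$, where $Y_1$ has $d$ columns, and put $R=\eta^2(Y'Y'^*+\eta^2)^{-1}$. Interlacing gives $\cK\le\Tr R\le\cK+d$. The upper left block of $(Y^*Y+\eta^2)^{-1}$ is $(\eta^2+Y_1^*RY_1)^{-1}$. Also $R\ge UU^*$ for an $n\times d$ isometry $U$ with $Y'^*U=0$. Given $Y'$, the matrix $\sqrt nU^*Y_1$ has the form $\chi+a$.

The law of $X$ is invariant under conjugation by the orthogonal or compact symplectic group, which acts transitively on the unit sphere of $\R^n$ or $\C^n$. For a uniform unit vector $v$ and $B\ge0$, the Paley--Zygmund inequality gives $\PP(v^*Bv\ge\Tr B/2n)\ge c$. Therefore, for $u>0$,
\begin{align*}
c\,\PP(\cK\ge u)&\le\PP\Big(\big[(Y^*Y+\eta^2)^{-1}\big]_{11}\ge\frac u{2n\eta^2},\ \Tr R\ge u\Big)\\
&\le C(\vartheta^2/u)^c\,\PP(\cK\ge u-d).
\end{align*}
We may take $c\le1/2$. Iteration yields $\PP(\cK\ge u)\le C(\vartheta^2/u)^ce^{-u}$, and the lemma follows.
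\end{proof}

Let $X_0$ be Gaussian with $\sigma=1$. Let $X_\tau-X_0$ be an independent matrix of i.i.d.\ complex Brownian motions of variance $\tau/n$. Then $X_\tau/\sqrt{1+\tau}$ is our Gaussian model with $\sigma=1/(1+\tau)$. For $\tau=O(1/n)$, this dilation does not affect limits of the rescaled process. Denote the rescaled process of $X_{u/n}$ by $\Xi_{n,u}$.

\begin{lem}\label{lem:couple}
For $f\in C_c^\infty(\C)$, $u\ge0$, $0<\vartheta\le1$ and $q\ge2$,
\[
\|\Xi_{n,u}(f)-\Xi_{n,0}(f)\|_q\le C_f\,q^2\big(\vartheta^{c/q}+u/\vartheta^2+\sqrt u/\vartheta\big).
\]
\end{lem}

\begin{proof}
Let $\eta=\vartheta/n$. At each time, $L(z,\eta)-L(z,0)=2\int_0^\eta\cK(z,\eta')\,d\eta'/\eta'$ has $L^q$ norm at most $Cq^2\vartheta^{c/q}$ by Lemma~\ref{lem:small}. By It\^o's formula, $L(z,\eta)$ has drift $\cK^2/(n\eta^2)$ and quadratic variation rate at most $2\cK/(n\eta^2)$. Apply Lemma~\ref{lem:small}, the Burkholder--Davis--Gundy inequality and \eqref{Girko}.
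\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Passing to subsequences, we may assume that $p$ converges and that $n(1-\sigma)$ is either bounded below by a positive constant or tends to zero.

In the first case the correlation functions converge locally uniformly, by Subsections~\ref{ss:b} and~\ref{ss:a}. So $\Xi_n$ is tight and all moments of $\Xi_n(f)$ converge. This proves (a), as $\Xi^\C$ is determined by its correlation functions.

For (b), let $f\ge0$ be smooth with compact support. The moments prescribed by $(R_k^s)$ do not depend on $x$, so we may bound them using $p=0$ and even $n$. Take a joint subsequential limit of $(\Xi_{n,s}(f),\Xi_{n,0}(f))$. The second component is distributed as $\Xi^0(f)$ and has exponential moments. By Lemma~\ref{lem:couple} with $\vartheta=1$, the first has $q$-th moment $m_q\le(Cq^2)^q$. Thus $\sum_qm_q^{-1/(2q)}=\infty$. By Carleman's criterion for laws on $[0,\infty)$, the moments determine the law. This proves existence and uniqueness of $\Xi^s$, and (b) for $s>0$.

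Now suppose $n(1-\sigma)\to0$. Lemma~\ref{lem:couple} with $\vartheta=u^{1/4}$ gives $\|\Xi_{n,u}(f)-\Xi_{n,0}(f)\|_2\le Cu^c$ for $u\le1$, uniformly in $n$ and $p$. At $p=0$ this shows that $\Xi^s\to\Xi^0$ as $s\to0$. For general $p$, compare with a fixed small $u>0$, let $n\to\infty$, and then let $u\to0$. This gives the remaining cases of (a) and (b).

The convergence statements in (c) follow from (a) and (b) by a diagonal argument. Injectivity on $(0,\infty)$ follows from \eqref{R10}. Finally, $\Xi^s$ has no conjugate pairs for $s>0$, since its two-point measure has a density, so it differs from $\Xi^0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:two}: two-moment universality}\label{sec:two}

Now $X$ is any matrix satisfying \eqref{model}. From Section~\ref{sec:gauss} we use only Lemma~\ref{lem:small}. For $U\in M_n(\C)$ write $\widehat U=\begin{psmallmatrix}0&U\\U^*&0\end{psmallmatrix}$, and let $G=G(z,\eta)=(\widehat Y-i\eta)^{-1}$.

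We regard $G$ as an $N\times N$ array of blocks $G_{ij}\in M_{2d}(\C)$ and put $\langle G\rangle=\frac1N\sum_iG_{ii}$. A matrix $A\in M_{2d}(\C)$ has four $d\times d$ blocks $A_{ab}$ and acts as $1_N\otimes A$. With $\Lambda=\diag(1,-1)$ we have $G^*=-\Lambda G\Lambda$. Hence the part of $G$ that commutes with $\Lambda$ is $i\im G$. With $\tr=d^{-1}\Tr$, set
\[
M=\begin{pmatrix}ig&-p\\-\bar p&ig\end{pmatrix},\qquad
\cS[A]=\diag(\tr A_{22},\tr A_{11}),\qquad
\cS^T[A]=\sigma\diag\big(J\tr J^TA_{22},\,J\tr J^TA_{11}\big).
\]
Let $G^{(i)}$ be the resolvent with block row and column $i$ removed, and let $\E_i$ be the expectation over that row and column. Let $\mathsf h$ be the $i$-th block column of $\widehat Y$ without its diagonal block. For $K$ independent of row and column $i$ and supported on the other indices, \eqref{model} gives
\begin{equation}\label{quad}
\E_i\,\mathsf h^*K\mathsf h=\cS[\langle K\rangle],\qquad \E_i\,\mathsf h^*K\bar{\mathsf h}=\cS^T[\langle K\rangle].
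\end{equation}
Both forms differ from their means by $O_\prec(\|K\|/n)$, by the standard moment bound for quadratic forms; see \cite{BK}.

\subsection{Overlaps of singular vectors}
We call $(p,\sigma)$ \emph{generic} if $\Gamma\ge n^{-1/100}$, and then put $\ell=n^{1/10}$ and $\omega=n^{1/100}$. Otherwise we put $\ell=n^{1/200}$ and $\omega=1$. Let $\eta_1=\ell/n$.

The symbol $\#$ stands for either nothing or $T$. Call $A\in M_{2d}(\C)$ \emph{$\#$-regular} if $\cS^\#[A]=0$. In the generic case we call every $A$ $T$-regular. The next lemma is a weak form of eigenstate thermalisation, in the spirit of \cite{CESeth,CEHS}.

\begin{lem}\label{lem:eth}
Let $z_1,z_2=p+O(n^{-1/2})$, and let $P_j$ be the spectral projection of $\widehat{X-z_j}$ on $[-\eta_1,\eta_1]$. If $A$ is bounded and $\#$-regular, then $\E\|P_1AP_2^\#\|^2\prec n^{-1/800}$.
\end{lem}

\begin{proof}
Let $G_j=G(z_j,\eta_1)$. For any bounded $A$, define
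\[
K=K(A)=N\eta_1^2\langle G_1AG_2^\#\rangle,\qquad \mathcal R=K-M\cS^\#[K]M^\# .
\]
By linearity we may assume that $A$ has only one nonzero block. Then
\begin{equation}\label{HS}
\tfrac14\|P_1AP_2^\#\|^2\le\eta_1^4\|G_1AG_2^\#\|^2=\eta_1^2\Tr\big[\im G_1\,A(\im G_2)^\#A^*\big]=-\Tr KA^* .
\end{equation}
By the Cauchy--Schwarz inequality and Lemma~\ref{lem:ll}, $K\prec\ell$.

\emph{Step 1.} We claim that if $K\prec\beta$ with $1\le\beta\le\ell$, then
\begin{equation}\label{Rbounds}
\mathcal R\prec\sqrt\beta,\qquad \E\mathcal R\prec\beta\ell^{-3/4}+\sqrt{\beta/\ell}.
\end{equation}
Define $K^{(i)}$ using the minors. The Schur complement formula and \eqref{quad} give
\begin{equation}\label{twoSchur}
N\eta_1^2(G_1AG_2^\#)_{ii}=(G_1)_{ii}\big(\cS^\#[K^{(i)}]+\Upsilon_i'+N\eta_1^2A\big)(G_2)_{ii}^\#,\qquad \E_i\Upsilon_i'=0 .
\end{equation}
Passing to the minor changes $\eta_1^2G_1AG_2^\#$ by a matrix of bounded rank and norm. Hence $K^{(i)}\prec\beta$, and $\Upsilon_i'\prec\sqrt\beta$ by \eqref{HS}.

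To compare $K^{(i)}$ with $K$ more precisely, use $G-G^{(i)}=G_{\cdot i}G_{ii}^{-1}G_{i\cdot}$ and $\|G_{\cdot i}\|^2+\|G_{i\cdot}\|^2\prec1/\eta_1$. With $B=G_1AG_2^\#$ this gives
\[
K-K^{(i)}\prec\eta_1^{3/2}(\|B_{i\cdot}\|+\|B_{\cdot i}\|)+\eta_1\|B_{ii}\| .
\]
By \eqref{HS} and \eqref{twoSchur}, the average of the right side over $i$ is $O_\prec(\sqrt{\beta/\ell})$.

Now average \eqref{twoSchur} over $i$ and insert $(G_j)_{ii}=M+O_\prec(\ell^{-1/2})$. This proves the first bound in \eqref{Rbounds}. In expectation, the term $M\Upsilon_i'M^\#$ vanishes. In the terms that contain $\cS^\#[K^{(i)}]$ and just one factor $(G_j)_{ii}-M$, we may apply $\E_i$ to that factor. By Lemma~\ref{lem:ll}, the result has $L^2$ norm $O_\prec(\ell^{-3/4})$. This proves the second bound.

\emph{Step 2.} For every $K\in M_{2d}(\C)$ and bounded $\#$-regular $A'$,
\begin{equation}\label{stab}
|\Tr KA'|\le C\omega\|K-M\cS^\#[K]M^\#\|+C\ell^{-1}\|K\| .
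\end{equation}
Indeed, with $k_a=\tr K_{aa}$,
\[
M\cS[K]M=\begin{pmatrix}|p|^2k_1-g^2k_2&-igp(k_1+k_2)\\-ig\bar p(k_1+k_2)&|p|^2k_2-g^2k_1\end{pmatrix}.
\]
Taking traces gives $2g^2(k_1+k_2)=O(\|\mathcal R\|)$. The diagonal blocks above pair to zero with $A'$, so \eqref{stab} follows. In the transposed case, with $k_a=\tr J^TK_{aa}$,
\[
M\cS^T[K]M^T=\sigma\begin{pmatrix}p^2k_1-g^2k_2&-ig(pk_1+\bar pk_2)\\-ig(pk_1+\bar pk_2)&\bar p^2k_2-g^2k_1\end{pmatrix}\otimes J .
\]
The resulting linear system for $(k_1,k_2)$ has determinant $\Gamma$, which settles the generic case. Otherwise we replace $\sigma$ by $1$ and $p$ by $x$, with an error $O(\sqrt\Gamma\|K\|)=O(\|K\|/\ell)$, and argue as in the untransposed case.

\emph{Step 3.} Steps 1 and 2 with $\beta=\ell$ give $\Tr K(A)A'\prec\omega\sqrt\ell$ for arbitrary $A$ and regular $A'$. Since $G^*=-\Lambda G\Lambda$,
\[
\overline{\Tr K(A)A'}=\Tr\big[K(\Lambda A'^*\Lambda)\,\Lambda A^*\Lambda\big].
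\]
Hence $K(A)\prec\omega\sqrt\ell$ for regular $A$. Use this value of $\beta$ in \eqref{Rbounds}, and apply \eqref{stab} to $\E K$ and $A^*$. We get $\E\Tr KA^*\prec\omega^2\ell^{-1/4}\le n^{-1/800}$, and \eqref{HS} finishes the proof.
\end{proof}

Let $\theta>0$ be a small constant, to be chosen later, and let
\[
\mathbf D=\{(z,\eta):|z-p|\le Cn^{-1/2},\ n^{-1-\theta}\le\eta\le n^{-1}\}.
\]
We write $O_*(a)$ for $O_\prec(n^{C_0\theta}a)$ with an absolute constant $C_0$. We write $a\approx b$ if $\E\|a-b\|=O_*(n^{-c_0})$ with an absolute $c_0>0$. By Lemma~\ref{lem:ll}, all entries of $G$ are $O_*(1)$ on $\mathbf D$.

\begin{lem}\label{lem:contr}
Let $G_1,G_2$ be resolvents at points of $\mathbf D$, and let $A$ be bounded. If $A$ is $\#$-regular, then every entry of $N^{-1}G_1AG_2^\#$ and of $N^{-1}G_1^\#AG_2$ is $\approx0$. If $\cS[A]=0$, then $\Tr\langle G_1\rangle A\approx\Tr MA$.
\end{lem}

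\begin{proof}
Rows and columns of $G_j$ have squared norm $O_*(n)$. Those of $G_j(1-P_j)$ have squared norm $O_\prec(n/\ell)$, because $|G_j|^2(1-P_j)\le2\im G(z_j,\eta_1)/\eta_1$. So the entries of $N^{-1}G_1AG_2^\#$ are $O_*(\|P_1AP_2^\#\|+\ell^{-1/2})$. The same argument applies to $G_1^TAG_2$, since $\|P_1^TAP_2\|=\|P_1\bar AP_2^T\|$.

For the last claim let $G'=G(z_1,\sqrt\ell/n)$. Then $\langle G'\rangle=M+O_\prec(\ell^{-1/4})$. The trace norm of $(G_1-G')(1-P_1)$ is at most $2\ell^{-1/2}\Tr\im G(z_1,\eta_1)\prec n\ell^{-1/2}$. Finally, $|\Tr(G_1-G')P_1A|\le\|G_1-G'\|\,\|P_1AP_1\|=O_*(n)\|P_1AP_1\|$.
\end{proof}

\subsection{Ward identities}
Let $\mu$ be a real signed measure on $\mathbf D$ with bounded variation and total mass zero, and put
\[
F(X)=\phi\Big(\int L(z,\eta)\,d\mu\Big).
\]
Denote by $\partial_U$ the real directional derivative in the direction $U\in M_n(\C)$. We write $\partial_{ij}^B$ when $U=E_{ij}\otimes B$. Directions are never differentiated, even if they are later chosen to depend on $X$. We have
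\begin{equation}\label{der}
\partial_UL=\Tr G\widehat U,\qquad \partial_UG=-G\widehat UG .
\end{equation}
By a \emph{derivative} we mean $\Phi=\partial_{U_1}\cdots\partial_{U_m}F$ with $U_a=E_{i_aj_a}\otimes B_a$, where $m\ge0$ and the $B_a$ are bounded. The $2m$ positions occupied by the indices $i_a,j_a$ are its \emph{slots}. We write $\Phi[U_a\to U]$ for the result of changing one direction.

By \eqref{der}, a derivative is a sum of $\mu$-integrals of products of resolvent entries, multiplied by derivatives of $\phi$. It is therefore $O_*(1)$. By the resolvent expansion, this remains true if one block of $X$ is replaced by any matrix of norm at most $n^{\theta-1/2}$. Taylor expansion in that block gives, for bounded $B$,
\begin{equation}\label{ibp}
\E\,\partial_{kl}^{X_{ij}B}\Phi=\frac1n\E\,\partial_{ij}^\xi\partial_{kl}^{\xi B}\Phi+\frac1{2n^{3/2}}\E\,(\partial_{ij}^\xi)^2\partial_{kl}^{\xi B}\Phi+O_*(n^{-2}),
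\end{equation}
where $\xi$ is a copy of $\xi_{ij}$ independent of $X$.

\begin{lem}[Rotation identity]\label{lem:rot}
Choose a slot of $\Phi$ carrying an index $i$, and an index $k$ that does not occur in $\Phi$. For each other slot $u$ carrying $i$, let $\Phi_u$ be obtained by changing $i$ to $k$ in the chosen slot and in $u$. Then
\[
\E\Phi=\sum_u\E\Phi_u+O_*(n^{-1}).
\]
In particular, $\E\Phi=O_*(n^{-1})$ if some index occupies an odd number of slots.
\end{lem}

\begin{proof}
Let $K=(E_{ki}-E_{ik})\otimes1$. The commutator with $K$ acts on each slot by $e_i\mapsto e_k$, $e_k\mapsto-e_i$. Let $\Psi$ be $\Phi$ with $k$ in the chosen slot. Since $F$ is invariant under unitary conjugation, $\partial_{[K,X]}F(X)$ vanishes identically in $X$. Differentiating this identity in the directions of $\Psi$ gives
\[
\Phi-\sum_u\Phi_u=\partial_{[K,X]}\Psi=\sum_l\big(\partial_{kl}^{X_{il}}-\partial_{il}^{X_{kl}}+\partial_{lk}^{X_{li}}-\partial_{li}^{X_{lk}}\big)\Psi .
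\]
Take expectations using \eqref{ibp}. The leading terms cancel in pairs, because all blocks have the same covariance. This proves the identity with error $O_*(n^{-1/2})$. By induction on the multiplicity, the statement on odd indices holds with the same error.

For all but boundedly many $l$, the index $l$ occupies exactly three slots in the terms of order $n^{-3/2}$. Their expectations therefore gain a factor $n^{-1/2}$, and both errors improve to $O_*(n^{-1})$.
\end{proof}

Let $\mathcal A=M_d(\C)$ in the generic case and $\mathcal A=\K$ otherwise.

\begin{lem}[Contraction identities]\label{lem:ward}
For a derivative $\Phi$ and bounded $B,C\in M_d(\C)$,
\begin{equation}\label{W1}
\frac1N\sum_k\E\,\partial_{kk}^B\Phi\approx0,\qquad \frac1N\sum_k\E\,\partial_{ik}^B\partial_{kj}^C\Phi\approx\E\,\partial_{ij}^{\bar pBC}\Phi .
\end{equation}
If $B,C\in\mathcal A$ and $\Pi=E_{jj}\otimes B^*C$, then
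\begin{equation}\label{W2}
\frac1N\sum_k\E\,\partial_{kj}^B\partial_{kj}^C\Phi\approx\E\,\partial_{jj}^{pB^*C}\Phi-\sum_{a=1}^m\E\,\Phi[U_a\to U_a\Pi].
\end{equation}
\end{lem}

\begin{proof}
Expand each left side by \eqref{der}. The index $k$ appears twice in every term. If both occurrences are in one resolvent entry, the sum over $k$ gives a block of $\langle G\rangle$. Otherwise it gives entries of $N^{-1}G_1AG_2^\#$ or $N^{-1}G_1^\#AG_2$.

In \eqref{W1}, one $k$ labels a row of $X$ and the other labels a column. So $A$ is off-diagonal, hence regular, and the terms of the second kind are negligible by Lemma~\ref{lem:contr}. By the same lemma, $\langle G\rangle_{12}\approx-p$ and $\langle G\rangle_{21}\approx-\bar p$. In the first identity, what remains contains the $\mu$-integral of the constant $\Tr M\widehat B$, which is zero. In the second, put $U=E_{ik}\otimes B$, $V=E_{kj}\otimes C$ and $U'=E_{ij}\otimes\bar pBC$. What remains arises by replacing $\widehat UG\widehat V+\widehat VG\widehat U$ with $-\widehat{U'}$. This turns $\partial_U\partial_VG$ into $\partial_{U'}G$ and $\partial_U\partial_VL$ into $\partial_{U'}L$, as required.

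Denote the left side of \eqref{W2}, for arbitrary $B,C$, by $\mathcal C(B,C)$. Both occurrences of $k$ now label rows. Lemma~\ref{lem:contr} lets us replace $\langle G\rangle_{11}$ and each untransposed insertion $A$ by their scalar parts. Each transposed insertion can be replaced by its component along $J$, or by zero in the generic case. Hence
\[
\mathcal C(B,C)\approx\lambda(B^*C)+\lambda'(B^TJC)
\]
for real-linear functionals $\lambda,\lambda'$ of norm $O_*(1)$, with $\lambda'=0$ in the generic case. By \eqref{model}, $\E\xi^*\xi=d$ and $\E\xi^TJ\xi=\sigma dJ$. In the non-generic case $B\in\K$, so $B^TJ=JB^*$, and $1-\sigma=O(n^{-1/100})$. In both cases, therefore,
\begin{equation}\label{Cxi}
\mathcal C(B,C)\approx d^{-1}\,\E_\xi\,\mathcal C(\xi,\xi B^*C).
\end{equation}

Now rescale the $j$-th block column of $X-p$. Since $(X-p)\Pi=Y\Pi+(z-p)\Pi$,
\[
\partial_{(X-p)\Pi}L=2\re\Tr\Pi-2\eta^2\re\Tr\big[(Y^*Y+\eta^2)^{-1}\Pi\big]+\partial_{(z-p)\Pi}L .
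\]
The first term has zero $\mu$-integral. The others are linear combinations of boundedly many resolvent entries, with coefficients $O(n^{-1/2})$. So the function $X\mapsto\partial_{(X-p)\Pi}F(X)$ and its derivatives are $O_*(n^{-1/2})$. Differentiating it in the directions of $\Phi$ gives
\[
\sum_k\partial_{kj}^{X_{kj}B^*C}\Phi-\partial_{jj}^{pB^*C}\Phi+\sum_a\Phi[U_a\to U_a\Pi]=O_*(n^{-1/2}).
\]
By \eqref{ibp}, the expectation of the first sum is the right side of \eqref{Cxi}, up to $O_*(n^{-1/2})$.
\end{proof}

\begin{prop}\label{prop:comp}
If $\theta$ is a sufficiently small absolute constant, then $|\E F(X)-\E F(X^G)|\le Cn^{-c}$ with an absolute $c>0$.
\end{prop}

\begin{proof}
Let $i\ne j$. We apply Lemma~\ref{lem:rot} four times, each time averaging over the new index $k$ and then using Lemma~\ref{lem:ward}. First, for every bounded $D$,
\[
\E\,\partial_{jj}^DF\approx\frac1N\sum_k\E\,\partial_{kk}^DF\approx0 .
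\]
Second, for bounded $B,C\in\mathcal A$,
\[
\E\,\partial_{ij}^B\partial_{ij}^CF\approx\frac1N\sum_k\E\,\partial_{kj}^B\partial_{kj}^CF\approx\E\,\partial_{jj}^{pB^*C}F\approx0 .
\]
Third, take $D=pB^*B$, so that $\bar pBD\in\mathcal A$. Then
\begin{align*}
\E\,\partial_{jj}^D(\partial_{ij}^B)^2F&\approx\frac1N\sum_k\E\big[\partial_{kk}^D(\partial_{ij}^B)^2+2\,\partial_{ik}^B\partial_{kj}^D\partial_{ij}^B\big]F\\
&\approx2\,\E\,\partial_{ij}^{\bar pBD}\partial_{ij}^BF\approx0 .
\end{align*}
Finally,
\begin{equation}\label{fourth}
\begin{split}
\E(\partial_{ij}^B)^4F&\approx\frac3N\sum_k\E(\partial_{kj}^B)^2(\partial_{ij}^B)^2F\\
&\approx3\,\E\,\partial_{jj}^D(\partial_{ij}^B)^2F-6\,\E\,\partial_{ij}^{BB^*B}\partial_{ij}^BF\approx0 .
\end{split}
\end{equation}
In the non-generic case, a block $\xi$ is within $O(\sqrt{1-\sigma})=O(n^{-1/200})$ of $(\xi+\widetilde\xi)/2\in\K$ in $L^2$. So in all cases \eqref{fourth} gives $\E(\partial_{ij}^\xi)^4F\approx0$ for an independent block $\xi$. Also $\E(\partial_{ij}^\xi)^3F=O_*(n^{-1})$ by Lemma~\ref{lem:rot}. Both bounds persist when $X_{ij}$ is set to zero, since this changes the expectation of a derivative by $O_*(n^{-1})$.

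Now replace the blocks of $X$ by those of $X^G$, one at a time. Every intermediate matrix satisfies \eqref{model}. Expand $F$ to fourth order around the matrix in which the current block is zero. The terms of order at most two agree. An off-diagonal replacement costs $O_*(n^{-5/2}+n^{-2-c_0})$, and a diagonal one costs $O_*(n^{-3/2})$. Summing over the blocks and taking $\theta$ small proves the proposition.
\end{proof}

\subsection{Removing the regularisation}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $\eta=n^{-1-\theta}$ and $z=p+w/\sqrt n$, and put $D(w)=L(z,\eta)-L(z,0)\ge0$. Let $\mathbb D_R$ be a centred disc containing the support of $f$. Since $\int\Delta f=0$, Proposition~\ref{prop:comp} applies to \eqref{Girko} with $L(z,\eta)$ in place of $L(z,0)$. It remains to show, for every matrix satisfying \eqref{model}, that
\begin{equation}\label{goal}
\PP\Big(\int_{\mathbb D_R}D\,d^2w>Cn^{-c}\Big)\le Cn^{-c}.
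\end{equation}

\emph{Step 1: $D$ is small at most points.} Let $\eta'=n^{-1-\theta/2}$. If $s_{\min}(Y)\le\eta'$, then $L(z,2\eta')-L(z,\eta')\ge\log\frac52$. For Gaussian entries, this nonnegative difference has mean $O(n^{-c})$ by Lemma~\ref{lem:small}. Proposition~\ref{prop:comp}, with $\mu$ a difference of two point masses, gives $\PP(s_{\min}(Y)\le\eta')\le Cn^{-c}$. On the complementary event, $D\le2n^{-\theta}\cK(z,\eta')\prec n^{-\theta}$. By Fubini's theorem and Markov's inequality, there is $c_1>0$ such that, with probability $1-O(n^{-c_1})$, we have $D\le n^{-c_1}$ on $\mathbb D_R$ outside a set of area $n^{-c_1}$.

\emph{Step 2: the Laplacian of $L(z,\eta)$.} We have
\[
\Delta_wL(z,\eta)=\frac{4\eta^2}n\Tr\big[(YY^*+\eta^2)^{-1}(Y^*Y+\eta^2)^{-1}\big]\ge0,
\]
and the same expression at $\eta=1$ is at most $4$. Let $\nu$ be the measure with this density on $\mathbb D_{4R}$, and let $\chi\ge1_{\mathbb D_{4R}}$ be a smooth cutoff. With $\sg$ and $g_*$ as in Appendix~\ref{app}, $\partial_\eta L=2n\sg$. Hence
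\[
\E\,\nu(\C)\le C-2n\int_\eta^1\!\int\Delta\chi(w)\,\E\sg(z,u)\,d^2w\,du .
\]
The range $u\le n^{-1+\delta}$ contributes $O_\prec(n^\delta)$. In the remaining range, Lemma~\ref{lem:ll} lets us replace $\E\sg$ by $g_*$ at a cost $O_\prec(1)$. After integrating by parts, $g_*$ contributes $O(1)$, because $\Delta_wg_*=O(1/n)$. Thus $\E\nu(\C)\prec1$, and $\nu(\C)\le n^{c_1/4}$ with probability $1-O(n^{-c})$.

\emph{Step 3: the exceptional set.} The function
\[
v(w)=D(w)+\frac1{2\pi}\int\log\frac{8R}{|w-w'|}\,d\nu(w')
\]
is superharmonic on $\mathbb D_{4R}$ and satisfies $v\ge D\ge0$ there. The weak Harnack inequality \cite[Theorem 8.18]{GT} gives $\|v\|_{L^2(\mathbb D_R)}\le C\inf_{\mathbb D_R}v$. On the events of Steps 1 and 2, the infimum is at most $C(1+\nu(\C))\le Cn^{c_1/4}$. By the Cauchy--Schwarz inequality, the exceptional set contributes at most $Cn^{-c_1/4}$ to the integral of $D$. This proves \eqref{goal}.
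\end{proof}

\appendix
\section{A local law on the imaginary axis}\label{app}

Local laws for the Hermitisation go back to \cite{BYY}. We need only a weak version, but for block entries and uniformly in $\sigma$, so we include the standard argument.

Let $\sg=\frac1{2n}\Tr\im G$ and $\Theta(u)=(u+\eta)^2+|z|^2-1-\eta/u$. Then $\Theta'(u)\ge2u$. For $|z|\le r'<1$ and $0\le\eta\le1$, the unique positive zero $g_*(z,\eta)$ of $\Theta$ is smooth and lies in $[c,1]$. Moreover $g_*(z,0)=\sqrt{1-|z|^2}$. Put
\[
M(v)=\frac1{v^2+|z|^2}\begin{pmatrix}iv&-z\\-\bar z&iv\end{pmatrix},\qquad M_*=M(\eta+g_*).
\]
The matrix $M_*$ differs from the matrix $M$ of Section~\ref{sec:two} by $O(\eta+|z-p|)$.

\begin{lem}\label{lem:ll}
Fix $\delta>0$. Uniformly for $|z|\le r'$ and $n^{-1+\delta}\le\eta\le1$, with $\ell=n\eta$,
\begin{gather*}
G_{ii}-M_*\prec\ell^{-1/2},\qquad \E_iG_{ii}-M_*\prec|\sg-g_*|+\ell^{-1},\\
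\E\sg-g_*\prec\ell^{-1},\qquad \E|\sg-g_*|^2\prec\ell^{-3/2}.
\end{gather*}
For $n^{-2}\le\eta\le1$, all entries of $G$ are $O_\prec(1+(n\eta)^{-1})$, simultaneously in $z$ and $\eta$.
\end{lem}

\begin{proof}
Since $Y$ is square, $\cS[\langle G\rangle]=i\sg$. Passing to a minor changes $\sg$ by $O(1/\ell)$. The Schur complement formula and \eqref{quad} therefore give
\[
G_{ii}^{-1}=M(\eta+\sg)^{-1}+\Upsilon_i+O(1/\ell),\qquad \E_i\Upsilon_i=0,\qquad \Upsilon_i\prec\sqrt{(1+\sg)/\ell}.
\]
As long as $\sg$ stays in a fixed compact subset of $(0,\infty)$, we can invert:
\begin{equation}\label{inv}
G_{ii}=M(\eta+\sg)-M(\eta+\sg)\Upsilon_iM(\eta+\sg)+O_\prec(1/\ell).
\end{equation}
Averaging the trace over $i$ gives $\Theta(\sg)\prec\ell^{-1/2}$, and hence $\sg-g_*\prec\ell^{-1/2}$. At $\eta=1$ the assumption on $\sg$ holds with overwhelming probability, since $(1+\|Y\|^2/n)^{-1}\le\sg\le1$. It propagates to all $\eta\ge n^{-1+\delta}$ along a grid of mesh $n^{-3}$, because $|\partial_\eta\sg|\le\eta^{-2}$. The first two bounds now follow from \eqref{inv}.

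Linearising the averaged equation at $g_*$ gives
\[
\sg-g_*=\frac1N\sum_i\lambda(\Upsilon_i)+O_\prec(1/\ell)
\]
for a bounded deterministic linear functional $\lambda$. Taking expectations proves the third bound. For the fourth, multiply by $\sg-g_*$. In the $i$-th summand, replace $\sg$ by its value for the $i$-th minor. The error is $O_\prec(\ell^{-3/2})$, and the new summand has mean zero.

Finally, for each coordinate $a$ the quantity $\eta\im G_{aa}$ increases with $\eta$, so $\im G_{aa}\prec1+(n\eta)^{-1}$. Integrating $|\partial_\eta G_{ab}|\le\max_c\im G_{cc}/\eta$ from $\eta$ to $1$ gives the entrywise bound. A net argument makes it simultaneous in $z$ and $\eta$.
\end{proof}

\end{document}
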